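# On mesoscopic fluctuations of linear statistics in multi-matrix models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study linear statistics of several interacting $n\times n$ Hermitian random matrices on the scales $n^{-\alpha}$, $0<\alpha<1$, with no smallness assumption on the interaction. We prove the Central Limit Theorem of the Gaussian Unitary Ensemble (GUE) in the bulk, on all these scales, for every uniformly convex polynomial multi-matrix model. We also prove it, away from finitely many points, for the two-matrix model with general polynomial potentials and any coupling. The fluctuations of different matrices are asymptotically independent. For a general confined non-convex model the same limit holds with a random centering. The proofs rest on a theorem of mesoscopic equilibrium for matrix Brownian motions coupled through an arbitrary Lipschitz drift.

## 1 Introduction

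Itzykson and Zuber [IZ] and Mehta [Me] began the study of coupled random matrices. A multi-matrix model is a probability measure

$$\frac1{Z_n}e^{-nS(X)}\,dX,\qquad X=(M_1,\dots,M_k),\tag{1.1}$$

on $k$-tuples of $n\times n$ Hermitian matrices. Usually $S=\operatorname{Tr}V(M_1,\dots,M_k)$ for a self-adjoint noncommutative polynomial $V$. The basic example is the two-matrix model

$$S=\operatorname{Tr}\big(V_1(M_1)+V_2(M_2)-\tau M_1M_2\big).\tag{1.2}$$

Let $x_*$ be a point where the limiting eigenvalue density of $M_1$ is positive, and let $0<\alpha<1$. The mesoscopic linear statistic $\operatorname{Tr}f(n^\alpha(M_1-x_*))$ involves about $n^{1-\alpha}$ eigenvalues. For the GUE its fluctuations are nevertheless of order one, and asymptotically Gaussian with variance

$$\sigma(f)^2=\frac1{4\pi^2}\iint\Big(\frac{f(u)-f(v)}{u-v}\Big)^2du\,dv=\frac1{2\pi}\int|\omega|\,|\hat f(\omega)|^2d\omega ,\tag{1.3}$$

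where $\hat f$ is the unitary Fourier transform. Does this remain true when the matrices interact strongly?

Results of this type go back to Boutet de Monvel and Khorunzhy [BK]. They are now known for Wigner matrices [HK], one-matrix models [BL], Dyson's Brownian motion [DJ, HL, LSY] and classes of matrices with correlated entries [EL]. In those settings the resolvent approximately solves a closed equation. For (1.1) the loop equations do not close in general, and there is no usable formula for the law of the eigenvalues.

Near the Gaussian model, Guionnet and Maurel-Segala [GM1] proved the macroscopic Central Limit Theorem, and Figalli and Guionnet [FG] proved microscopic universality by transport maps. See [JNP] for recent work on such maps. For (1.2) with one quartic and one even potential, local statistics were found by Riemann–Hilbert methods [DK, Mo, DKM]. Breuer and Duits [BD] derived macroscopic Central Limit Theorems from the asymptotics of recurrence coefficients, where these are known. Guionnet, Huang and Wang [GHW] recently proved microscopic universality for polynomials in independent Wigner matrices. To our knowledge, the mesoscopic Central Limit Theorem has remained open both for general convex interactions and for (1.2) with general potentials.

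Our starting point is an idea of Duits and Johansson [DJ]. For Dyson's Brownian motion with random initial points, they split a mesoscopic statistic into its conditional mean and a remainder. The remainder has GUE fluctuations once the elapsed time is much larger than the scale. The conditional mean sees the initial points only through a Poisson smoothing of the test function. We apply this splitting to the Langevin dynamics of (1.1), started in equilibrium. Its eigenvalues do not follow Dyson's equation, and its drift is not small. However, the conditional mean of the final matrix has no drift, and its covariance is that of a matrix Brownian motion up to a relative error proportional to the remaining time. This is enough to recover the Poisson smoothing as a matrix inequality.

The outcome is that, in the bulk of every confined model, a mesoscopic statistic is the sum of a Gaussian with variance (1.3) and an asymptotically independent conditional mean (Theorem 2.3). We show that the conditional mean does not fluctuate in convex models (Theorem 2.2) or in the two-matrix model, convex or not (Theorem 2.4).

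## 2 Statement of results

### 2.1 Notation and assumptions

Let $\mathcal H$ be the space of $n\times n$ Hermitian matrices with inner product $\operatorname{Tr}AA'$. We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm, also on $\mathcal H^k$, $\|\cdot\|$ for operator norms, and $\operatorname{tr}=n^{-1}\operatorname{Tr}$. The number $k$ and the constants $c,C>0$ do not depend on $n$. All results also hold along subsequences.

Let $\mu_n^{(a)}(X)$ be the empirical eigenvalue measure of $M_a$. For a probability measure $\mu$ put $m_\mu(z)=\int(u-z)^{-1}d\mu(u)$. We call $x$ a *bulk point* of $\mu$ if $m_\mu(x+i\eta)$ has a finite limit with positive imaginary part as $\eta\downarrow0$.

Fix a non-empty set $I\subset\{1,\dots,k\}$. For $a\in I$ fix $x_a\in\mathbb R$, $\alpha_a\in(0,1)$ and a real $f_a\in C_c^\infty(\mathbb R)$, and set

$$Y_n(X)=\Big(\operatorname{Tr}f_a\big(n^{\alpha_a}(M_a-x_a)\big)\Big)_{a\in I}.\tag{2.1}$$

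Let $\mathcal G$ be a vector of independent centered Gaussians with variances $\sigma(f_a)^2$.

A sequence of laws on $\mathcal H^k$ satisfies the *Poincaré inequality* if

$$\operatorname{Var}\Phi\le\frac Cn\,\mathbb E\|\nabla\Phi\|_2^2\tag{2.2}$$

for all Lipschitz $\Phi$. Point masses satisfy it.

We call the model (1.1) *admissible* if one of the following holds.

**(a)** $S=S_n$ is $C^2$ and $\|\operatorname{Hess}S\|\le C$ everywhere.

**(b)** $S=\operatorname{Tr}V$ for a fixed polynomial $V$, and the model is *confined*: $\mathbb P(\max_a\|M_a\|>R)\le Ce^{-cn}$ for some $R$.

Lemma A.1 verifies confinement for uniformly convex models, for the two-matrix model, and for $V=\sum_aM_a^{2d}+U$ with any $U$ of degree less than $2d$.

### 2.2 Interacting matrix diffusions

Let $B$ be a standard Brownian motion in $\mathcal H^k$, independent of $X_0$, and consider

$$dX_t=n^{-1/2}dB_t+b(X_t)\,dt,\qquad b=b_n\in C^1(\mathcal H^k,\mathcal H^k),\qquad\|Db\|\le C.\tag{2.3}$$

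The drift need not be a gradient or respect unitary conjugation.

**Theorem 2.1.** *Fix $T>0$ and let the law of $X_0$ satisfy (2.2). For $a\in I$, suppose that $\mathbb E\mu_n^{(a)}(X_T)$ converges weakly to a probability measure with bulk point $x_a$. Then*

$$Y_n(X_T)-\mathbb EY_n(X_T)\to\mathcal G$$

*in distribution, and the covariance matrix converges to that of $\mathcal G$.*

### 2.3 Multi-matrix models

**Theorem 2.2.** *Let (1.1) be admissible and satisfy (2.2). For $a\in I$, suppose that $\mathbb E\mu_n^{(a)}$ converges weakly to a probability measure with bulk point $x_a$. Then $Y_n-\mathbb EY_n\to\mathcal G$ in distribution, and the covariance matrix converges to that of $\mathcal G$.*

By the Brascamp–Lieb inequality, (2.2) holds if $\operatorname{Hess}S\ge c$. The theorem therefore covers every uniformly convex polynomial model. For $k=1$ it covers every random matrix with $c\le\operatorname{Hess}S\le C$, with no assumption of invariance, independence or decay of correlations.

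For general models we use the stationary Langevin dynamics

$$dX_t=n^{-1/2}dB_t-\tfrac12\nabla S(X_t)\,dt,\qquad X_0\text{ distributed as (1.1)}.\tag{2.4}$$

This process is reversible, and it does not explode because its symmetrizing measure is finite. Each $X_t$ has law (1.1).

**Theorem 2.3.** *Let (1.1) be admissible and fix $T>0$. Suppose that $(\mu_n^{(a)})_{a\in I}$ converges in law to possibly random probability measures $(\mu^{(a)})_{a\in I}$, and that each $x_a$ is almost surely a bulk point of $\mu^{(a)}$. Then the conditional law, given $X_0$, of*

$$Y_n(X_T)-\mathbb E[Y_n(X_T)\mid X_0]$$

*converges in probability to the law of $\mathcal G$. Moreover, $Y_n(X_T)-Y_n(X_0)\to\sqrt2\,\mathcal G$ in distribution.*

### 2.4 The two-matrix model

In the next result we assume neither convexity nor symmetry, and the limiting supports may have several components.

**Theorem 2.4.** *Consider (1.2) with $\tau\neq0$ and real polynomials $V_1,V_2$ of even degrees at least four and with positive leading coefficients. Let $n\to\infty$ along a sequence on which $\mathbb E\mu_n^{(a)}\to\mu^{(a)}$ for $a=1,2$. There are finite sets $\mathcal E_1,\mathcal E_2$ such that, for all $x_a\in\operatorname{supp}\mu^{(a)}\setminus\mathcal E_a$, all $\alpha_a\in(0,1)$ and all real $f_a\in C_c^\infty(\mathbb R)$,*

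$$Y_n-\mathbb EY_n\to\mathcal G\quad\text{in distribution.}$$

Guionnet [Gu] characterized the limits $\mu^{(a)}$ by a variational problem with a unique solution. We do not use this fact.

### 2.5 Further remarks

**Remark 2.5.** The random centering in Theorem 2.3 cannot be dropped for all admissible models. Take $S=\frac12\operatorname{Tr}M^2+nu(\operatorname{tr}M)$, where $u\in C_c^\infty$ is even and $\xi^2/2+u(\xi)$ is minimal exactly at $\pm\frac12$. The limit $\mu$ is then a semicircle law shifted by a random amount $\pm\frac12$. At the point $1$, a statistic with $\int f\ne0$ has fluctuations of order $n^{1-\alpha}$.

**Remark 2.6.** In Theorem 2.2, integration by parts shows that the limiting measure has finite free Fisher information. It is therefore absolutely continuous [MS, Ch. 8], and its bulk points have full mass. This is not needed in the proofs.

**Remark 2.7.** We do not determine which other non-convex polynomial models allow a deterministic centering, or whether $\mathcal E_a$ can be chosen to contain no bulk points.

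### 2.6 Overview of the rest of the paper

Theorem 2.1 is proved in Section 3, Theorems 2.2 and 2.3 in Section 4, and Theorem 2.4 in Section 5. Two technical inputs are deferred: a local law to Section 6, and a variance bound for the two-matrix model to Section 7. The Appendix treats confinement. For standard facts on Poincaré inequalities and symmetric semigroups we refer to [BGL].

## 3 Proof of Theorem 2.1

We fix $a\in I$ and drop it from the notation. After a translation, $x_a=0$. Let $\Pi X=M_a$, let $\mathbb E_t$ denote conditional expectation given the process up to time $t$, and write $r=T-t$ throughout. Put

$$\eta=n^{-\alpha},\qquad g(x)=f(x/\eta),\qquad\varepsilon=\tfrac1{100}\min(\alpha,1-\alpha),\qquad\eta_*=n^{-\varepsilon}\eta .$$

Let $\mu$ be the limiting measure, $m_*=m_\mu(i0)$ and $y_*=\operatorname{Im}m_*>0$. We always take $n$ large.

### 3.1 Removing the drift

The derivative $J_{t,u}$ of the flow $X_t\mapsto X_u$ satisfies

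$$J_{t,u}=1+\int_t^uDb(X_s)J_{t,s}\,ds,\qquad\|J_{t,u}-1\|\le C(u-t).\tag{3.1}$$

For $\Phi\in C^1$ with bounded gradient, the Clark–Ocone formula [Nu] reads

$$\Phi(X_T)=\mathbb E_t\Phi(X_T)+n^{-1/2}\int_t^T\langle Z_u,dB_u\rangle,\qquad Z_u=\mathbb E_u\big[J_{u,T}^*\nabla\Phi(X_T)\big].\tag{3.2}$$

Here $\mathbb E_t\Phi(X_T)$ is a function of $X_t$ with gradient $Z_t$. Using this with $t=0$ and an arbitrary terminal time, we see that the law of $X_t$ satisfies (2.2), uniformly for $t\le T$.

Now define

$$H_t=\mathbb E_t[\Pi X_T],\qquad G_t(z)=(H_t-z)^{-1},\qquad m_t(z)=\operatorname{tr}G_t(z).$$

Then $H_T=\Pi X_T$. Martingale embeddings of this kind are familiar from stochastic localization, see [EMZ]. By (3.1) and (3.2),

$$dH_t=n^{-1/2}\Gamma_t\,dB_t,\qquad\Gamma_t=\mathbb E_t[\Pi J_{t,T}],\qquad\|\Gamma_t\Gamma_t^*-1\|\le Cr.\tag{3.3}$$

**Lemma 3.1.** *Let $z_t$ be an adapted $C^1$ path in the upper half plane $\mathbb C_+$, and let $G=G_t(z_t)$. Then*

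$$dG=-G\,dH_t\,G+G\big(m_t(z_t)+\dot z_t+R_t(z_t)\big)G\,dt,\qquad\|R_t(z)\|\le Cr\Big(\frac{\operatorname{Im}m_t(z)}{\operatorname{Im}z}\Big)^{1/2}.\tag{3.4}$$

*Proof.* Let $(e_j)$ be an orthonormal basis of $\mathcal H$ consisting of eigenvectors of $\Gamma_t\Gamma_t^*$, with eigenvalues $c_j$. Every orthonormal basis satisfies $\sum_je_jAe_j=(\operatorname{Tr}A)1$. Itô's formula thus gives the identity with

$$R_t(z)=\frac1n\sum_j(c_j-1)e_jG_t(z)e_j .$$

If $P$ is a rank one orthogonal projection, the matrices $e_jPe_j$ are positive semidefinite and sum to $1$. Hence $\|\sum_j(c_j-1)e_jPe_j\|\le Cr$. The spectral decomposition of $G_t$ gives $\|R_t\|\le Cr\operatorname{tr}|G_t|$. Finally, $(\operatorname{tr}|G_t|)^2\le\operatorname{tr}|G_t|^2=\operatorname{Im}m_t/\operatorname{Im}z$. ∎

### 3.2 A local law

For $d>0$ let

$$\mathcal D(d)=\{(r,z):\ r\ge0,\ \operatorname{Im}z\ge\eta_*+ry_*/4,\ r+|z|\le d\}.$$

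**Proposition 3.2.** *Let $0$ be a bulk point of a probability measure $\mu$, and let $0<\delta\le y_*/16$. There are $r_0\in(0,T)$ and a weak neighborhood $\mathcal U$ of $\mu$ with the following property. For any law of $X_0$ there is an event $\Omega_0$ with $\mathbb P(\Omega_0^c)\le e^{-n^\varepsilon}$ such that, on $\Omega=\Omega_0\cap\{\mu_n(X_T)\in\mathcal U\}$,*

$$|m_{T-r}(z)-m_*|\le2\delta\qquad\text{for }(r,z)\in\mathcal D(r_0),\tag{3.5}$$

$$|m_{T-r}(z)-m_{T-r'}(z')|\le n^{-31\varepsilon}\qquad\text{for }(r,z),(r',z')\in\mathcal D(n^{2\varepsilon}\eta).\tag{3.6}$$

The proof is in Section 6. In this section we take $\delta=\varepsilon y_*/6$. By (3.4) and (3.5), on $\Omega$,

$$\|R_t(z)\|\le C\sqrt r\qquad\text{for }(r,z)\in\mathcal D(r_0).\tag{3.7}$$

For Lipschitz $h$, the function $\operatorname{tr}h(M)$ has Lipschitz constant $O(n^{-1/2})$. Exponential concentration under (2.2) therefore gives $\mathbb P(\mu_n(X_T)\notin\mathcal U)\le Ce^{-cn}$. So $\mathbb P(\Omega^c)=O(n^{-D})$ for every $D$.

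For Hermitian matrices we write $A\preceq A'$ if $A\le A'+\xi1$, where $\xi$ is a scalar with $\mathbb E\xi^2=O(n^{-D})$ for every $D$, uniformly in the time parameters. All resolvents below are bounded by $n$. Thus $\Omega^c$ contributes at most $n^C\,\mathbb E_t\mathbf 1_{\Omega^c}$ to the conditional expectations, and this is absorbed by $\preceq$.

### 3.3 Poisson smoothing

Set

$$w_t=i\eta+rm_*,\qquad W_t=\operatorname{Im}G_t(w_t)=(\operatorname{Im}w_t)\,|G_t(w_t)|^2 .$$

Fix $t_0<T$, independent of $n$, so close to $T$ that for $t\in[t_0,T]$ we have $(r,w_t)\in\mathcal D(r_0)$, $\operatorname{Im}w_t\le1$, and the bound in (3.7) is at most $\delta$. By (3.5),

$$\mathbb E\operatorname{tr}W_t^2\le\mathbb E\operatorname{tr}|G_t(w_t)|^2\le\frac C{r+\eta}.\tag{3.8}$$

Since a resolvent $G$ is normal, for every matrix $\Xi$ and vector $v$ we have

$$|\langle v,G\,\Xi\,Gv\rangle|\le\|\Xi\|\,\langle v,|G|^2v\rangle.\tag{3.9}$$

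**Lemma 3.3.** *For $t_0\le t\le u\le T$ we have $\mathbb E_tW_u\preceq n^{\varepsilon/2}W_t$.*

*Proof.* Apply (3.4) along $w_t$. On $\Omega$ the middle factor of the drift has norm at most $3\delta=\varepsilon y_*/2$. By (3.9), the drift of $W_t$ is then at most $\frac12\varepsilon y_*W_t/\operatorname{Im}w_t$. Since $\frac d{dt}\operatorname{Im}w_t=-y_*$, the drift of $(\operatorname{Im}w_t)^{\varepsilon/2}W_t$ is negative semidefinite on $\Omega$. Take conditional expectations and use $\operatorname{Im}w_t/\operatorname{Im}w_u\le n$. ∎

Let $r_1=n^\varepsilon\eta$ and $t_1=T-r_1$. Put $\hat m=m_{t_1}(w_{t_1})$ if this number is within $2\delta$ of $m_*$, and $\hat m=m_*$ otherwise. Thus $\hat m$ is known at time $t_1$, and $\hat y=\operatorname{Im}\hat m\ge y_*/2$. Let $\mathcal P_s$ be convolution with the Poisson kernel $P_s(x)=\frac1\pi\frac s{x^2+s^2}$. We compare

$$D_t=\mathbb E_t\,g'(H_T)\qquad\text{and}\qquad\widehat D_t=\mathbf 1_{t\ge t_1}\,(\mathcal P_{r\hat y}\,g')(H_t-r\operatorname{Re}\hat m).$$

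We use the Helffer–Sjöstrand formula [DS, Ch. 8] in the following form. For real $\varphi\in C_c^\infty$ there is a complex measure $\nu_\varphi$ on a bounded subset of $\mathbb C_+$ such that

$$\varphi(x)=\operatorname{Re}\int\frac{d\nu_\varphi(\zeta)}{x-\zeta},\qquad\int(\operatorname{Im}\zeta)^{-D}d|\nu_\varphi|<\infty\quad\text{for all }D\ge0.\tag{3.10}$$

The operator $\mathcal P_s$ maps $(x-\zeta)^{-1}$ to $(x-\zeta-is)^{-1}$. Hence, for $t\ge t_1$,

$$D_t=\operatorname{Re}\int\mathbb E_tG_T(\eta\zeta)\,d\nu_{f'}(\zeta),\qquad\widehat D_t=\operatorname{Re}\int G_t(\eta\zeta+r\hat m)\,d\nu_{f'}(\zeta),\tag{3.11}$$

where $\operatorname{Re}$ denotes the Hermitian part. We may restrict such integrals to $\operatorname{Im}\zeta\ge2n^{-\varepsilon}$. This changes the underlying functions of $x$ by $O(n^{-D})$ in both $L^\infty$ and $L^2$.

**Lemma 3.4.** *For $t\in[t_0,T]$,*

$$\mathbb E\operatorname{tr}(D_t-\widehat D_t)^2\le\frac{Cn^{-\varepsilon}}{r+\eta}.$$

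*Proof.* First let $t\ge t_1$. For $\zeta$ in the restricted domain, the path $z_u=\eta\zeta+(T-u)\hat m$, $u\in[t_1,T]$, is adapted, and $(T-u,z_u)\in\mathcal D(n^{2\varepsilon}\eta)$. By (3.4),

$$\mathbb E_tG_T(\eta\zeta)-G_t(z_t)=\int_t^T\mathbb E_t\big[G_u(z_u)\,\Xi_u\,G_u(z_u)\big]du,\qquad\Xi_u=m_u(z_u)-\hat m+R_u(z_u).$$

On $\Omega$ we have $\|\Xi_u\|\le n^{-30\varepsilon}$ by (3.6) and (3.7). Also $|z_u-w_u|\le Cn^\varepsilon\operatorname{Im}z_u$, so that

$$|G_u(z_u)|^2\le Cn^{2\varepsilon}\,W_u/\operatorname{Im}w_u .$$

Now (3.9), (3.11) and Lemma 3.3 give

$$\pm(D_t-\widehat D_t)\preceq Cn^{-28\varepsilon}\int_t^T\frac{\mathbb E_tW_u}{\operatorname{Im}w_u}\,du\preceq n^{-\varepsilon}W_t.\tag{3.12}$$

Next, $|P_s'|\le P_s/s$ implies $|\mathcal P_sg'(x)|\le C\eta/(x^2+s^2)$ for $s\ge\eta$. With $s=r_1\hat y$ this gives $\pm\widehat D_{t_1}\le C(\eta/r_1)W_{t_1}$. Together with (3.12) we get $\pm D_{t_1}\preceq Cn^{-\varepsilon}W_{t_1}$. For $t<t_1$ we have $D_t=\mathbb E_tD_{t_1}$ and $\widehat D_t=0$, so Lemma 3.3 applies again. In both cases,

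$$\pm(D_t-\widehat D_t)\preceq Cn^{-\varepsilon/2}W_t .$$

If $\pm A\le A'$, then $\operatorname{Tr}A'^2-\operatorname{Tr}A^2=\operatorname{Tr}(A'-A)(A'+A)\ge0$. The lemma now follows from (3.8). ∎

**Lemma 3.5.** *Uniformly on $\Omega$, we have $\operatorname{tr}\widehat D_t^2\le C/\eta$ and $\int_{t_1}^T\operatorname{tr}\widehat D_t^2\,dt\to\sigma(f)^2$.*

*Proof.* Let $z,z'$ be points $\eta\zeta+r\hat m$ with $\zeta$ in the restricted domain, or conjugates of such points. Then

$$\operatorname{tr}G_t(z)G_t(z')=\frac{m_t(z)-m_t(z')}{z-z'}=\frac{\hat y}\pi\int\frac{dx}{(x-z)(x-z')}+O\Big(\frac{n^{-31\varepsilon}}{r+\eta_*}\Big).$$

For points in opposite half planes this is immediate from (3.6). For points in the same half plane the integral vanishes, and we use (3.6) with Cauchy's estimate on discs of radius $\eta_*+ry_*/4$. By (3.11),

$$\operatorname{tr}\widehat D_t^2=\frac{\hat y}\pi\|\mathcal P_{r\hat y}\,g'\|_{L^2}^2+O\Big(\frac{n^{-31\varepsilon}}{r+\eta_*}\Big).$$

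This is $O(1/\eta)$. By Plancherel's theorem, its integral over $0\le r\le r_1$ equals

$$\frac1{2\pi}\int|\omega|\,|\hat f(\omega)|^2\big(1-e^{-2n^\varepsilon\hat y|\omega|}\big)d\omega+O(n^{-31\varepsilon}\log n),$$

which tends to $\sigma(f)^2$. ∎

### 3.4 Proof of Theorem 2.1

Apply (3.2) to $\Phi(X)=\operatorname{Tr}g(\Pi X)$, whose gradient is $\Pi^*g'(\Pi X)$. Insert (3.1) and condition at time $u$ inside the integral. This gives

$$Z_t=\Pi^*D_t+\int_t^T\mathbb E_t\big[J_{t,u}^*\,Db(X_u)^*\,\Pi^*D_u\big]du .$$

Write $[Z]=(n^{-1}\mathbb E\|Z\|_2^2)^{1/2}$. By Lemmas 3.4 and 3.5,

$$\int_{t_0}^T[D_u]\,du\le Cn^{-\varepsilon/2}+Cr_1\eta^{-1/2}\le Cn^{-\varepsilon/2}.$$

Consequently,

$$[Z_t-\Pi^*\widehat D_t]^2\le\frac{Cn^{-\varepsilon}}{r+\eta},\qquad t_0\le t\le T.\tag{3.13}$$

The Poincaré inequality for $X_{t_0}$ gives $\operatorname{Var}(\mathbb E_{t_0}\Phi(X_T))\le C[Z_{t_0}]^2\le Cn^{-\varepsilon}$. By (3.2), (3.13) and the Itô isometry,

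$$\Phi(X_T)-\mathbb E\Phi(X_T)=n^{-1/2}\int_{t_1}^T\operatorname{Tr}\big(\widehat D_t\,d(\Pi B_t)\big)+O_{L^2}\big(n^{-\varepsilon/2}\sqrt{\log n}\big).\tag{3.14}$$

By Lemma 3.5, the quadratic variation of the integral tends to $\sigma(f)^2$ in $L^1$. For different $a\in I$ the integrals are driven by independent components of $B$, so their covariations vanish. A sequence of continuous martingales starting at zero, whose terminal quadratic variations converge in probability to a constant, has asymptotically Gaussian terminal values with that variance. Applying this to linear combinations proves the convergence in distribution. The convergence of covariances also follows from (3.14). ∎

## 4 Proofs of Theorems 2.2 and 2.3

**Lemma 4.1.** *For an admissible model there is a drift $b$ as in (2.3) such that the solution $\widetilde X$ of (2.3) with $\widetilde X_0=X_0$ agrees with (2.4) on $[0,T]$, outside an event of probability $Ce^{-cn}$.*

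*Proof.* In case (a) take $b=-\frac12\nabla S$. In case (b), choose a bounded smooth $\phi$ with $|\phi'|\le1$ and $\phi(x)=x$ for $|x|\le R+1$. Put

$$b(X)=-\tfrac12(\nabla S)\big(\phi(M_1),\dots,\phi(M_k)\big).$$

The map $M\mapsto\phi(M)$ is smooth and $1$-Lipschitz for $\|\cdot\|_2$. The components of $\nabla S$ are fixed polynomials, so they are Lipschitz for $\|\cdot\|_2$ on operator norm balls, uniformly in $n$. Thus $\|Db\|\le C$.

The two processes agree until some $\|M_a\|$ reaches $R+1$, and until then the drift is bounded in operator norm. Divide $[0,T]$ into intervals of a small fixed length. By stationarity, all norms are at most $R$ at the division points, with probability $1-Ce^{-cn}$. On each interval the drift contributes at most $1/3$ in operator norm. So does $n^{-1/2}B$, with probability $1-Ce^{-cn}$. On these events the level $R+1$ is not reached. ∎

Since $|Y_n|\le Cn$, we may replace $X_T$ by $\widetilde X_T$ in all laws, moments and conditional means.

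*Proof of Theorem 2.2.* Apply Theorem 2.1 to $\widetilde X$ with $T=1$, and recall that $X_1$ has law (1.1). ∎

*Proof of Theorem 2.3.* Let $\nu_n^{(a)}=\mathbb E[\mu_n^{(a)}(\widetilde X_T)\mid X_0]$. Given $X_0$, the law of $\widetilde X_T$ satisfies (2.2) with a deterministic constant. Hence the integrals of a bounded Lipschitz function against $\nu_n^{(a)}$ and $\mu_n^{(a)}(\widetilde X_T)$ differ by $O(1/n)$ in $L^2$. It follows that $(\nu_n^{(a)})_{a\in I}\to(\mu^{(a)})_{a\in I}$ in law.

By Skorokhod's theorem and regular conditional distributions, we can realize the initial conditions for all $n$ on one probability space so that this convergence is almost sure. Theorem 2.1, with deterministic initial conditions, then applies to almost every realization. This proves the first claim.

By reversibility, $X_0$ and $X_T$ are independent and identically distributed given $X_{T/2}$. The second claim follows from the first with $T/2$ in place of $T$. ∎

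## 5 Proof of Theorem 2.4

A non-convex two-matrix model need not satisfy (2.2). We use loop equations instead to show that the conditional mean in Theorem 2.3 is asymptotically constant.

After rescaling $M_2$ we may take $\tau=1$, and by symmetry it suffices to treat the statistic of $M_1$. Put $\mathcal R=1+\|M_1\|+\|M_2\|$. By Lemma A.1, every fixed moment of $\mathcal R$ is bounded, and $\mathcal R\le C$ outside an event of exponentially small probability.

### 5.1 Preliminaries

**Lemma 5.1.** *For each $l$ we have $\operatorname{Var}\operatorname{Tr}M_1^l\le C_l$.*

This is proved in Section 7. The limit $\mu=\mu^{(1)}$ has compact support and is determined by its moments. Chebyshev's inequality therefore gives

$$\mathbb P(\mu_n^{(1)}\notin\mathcal U)=O(n^{-2})\tag{5.1}$$

for every weak neighborhood $\mathcal U$ of $\mu$.

For a smooth vector field $v$ on $\mathcal H^2$ with polynomially bounded derivatives, put

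$$\Lambda(v)=\operatorname{div}v-n\langle\nabla S,v\rangle .$$

Integration by parts gives

$$\mathbb E[\Phi\,\Lambda(v)]=-\mathbb E\langle\nabla\Phi,v\rangle,\qquad\mathbb E\Lambda(v)^2=\mathbb E\big[\operatorname{Tr}(Dv)^2+n\operatorname{Hess}S(v,v)\big].\tag{5.2}$$

We extend $\Lambda$ complex-linearly to fields whose components are not Hermitian. Then

$$\mathbb E|\Lambda(v)|^2\le\mathbb E\big[\|Dv\|_{HS}^2+Cn\mathcal R^C\|v\|_2^2\big].\tag{5.3}$$

To apply this, note that the map $A\mapsto PAQ$ has Hilbert–Schmidt norm $\|P\|_2\|Q\|_2$ and trace $\operatorname{Tr}P\operatorname{Tr}Q$.

**Lemma 5.2.** *The mixed moments $\theta_{l,j}=\operatorname{tr}(M_1^lM_2^j)$ have convergent means and variances $O(n^{-2})$.*

*Proof.* For $j=0$ this follows from Lemma 5.1 and the norm bound. For $v=(M_1^lM_2^j,0)$ we have

$$n^{-2}\Lambda(v)=\theta_{l,j+1}-\operatorname{tr}\big(V_1'(M_1)M_1^lM_2^j\big)+\sum_{i<l}\theta_{i,0}\,\theta_{l-1-i,j}.$$

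The left side is $O(1/n)$ in $L^2$ by (5.3). Induction on $j$, with the norm bound for the products, proves the claim. ∎

### 5.2 The loop equations

The following elimination is the one that gives the spectral curve in the physics literature [St, Ey]. We keep the random error terms. For $z\in\mathbb C_+$ let

$$G=(M_1-z)^{-1},\qquad m=\operatorname{tr}G,\qquad y=m+V_1'(z),\qquad u_j=\operatorname{tr}(GM_2^j),$$

$$q_j(z)=\operatorname{tr}\big((V_1'(M_1)-V_1'(z))\,G\,M_2^j\big).$$

Thus $q_j$ is a polynomial in $z$ of degree less than $\deg V_1'$, and its coefficients are linear combinations of the $\theta_{l,j}$.

Write $V_2'(y)=\sum_{j\le d}\gamma_jy^j$. Take $v_j=(GM_2^j,0)$ for $0\le j<d$ and $v_d=(0,G)$, and set $L_j=n^{-2}\Lambda(v_j)$. A direct computation gives

$$L_j=u_{j+1}-yu_j-q_j\quad(j<d),\qquad L_d=1+zm-\sum_{j\le d}\gamma_ju_j .$$

Solve the first equations for $u_j$, starting from $u_0=m$, and substitute in the last. With $U_i(y)=\sum_{j>i}\gamma_jy^{j-1-i}$ the result is

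$$Q_n(z,m)=-L_d-\sum_{i<d}U_i(y)\big(L_i+q_i-\mathbb Eq_i\big),\tag{5.4}$$

where $Q_n$ is the deterministic polynomial

$$Q_n(z,m)=(V_2'(y)-z)\,m-1+\sum_{i<d}U_i(y)\,\mathbb Eq_i(z),\qquad y=m+V_1'(z).$$

By (5.3),

$$\mathbb E|L_j|^2\le Cn^{-4}\,\mathbb E\big[\mathcal R^C\big(\|G\|_2^4+n\|G\|_2^2\big)\big].\tag{5.5}$$

By Lemma 5.2, the coefficients of $Q_n$ converge to those of a polynomial $Q$.

**Lemma 5.3.** *There is a finite set $\mathcal E_1$ such that every $x\in\operatorname{supp}\mu\setminus\mathcal E_1$ is a bulk point and $m_\mu(x+i0)$ is a simple zero of $Q(x,\cdot)$.*

*Proof.* For fixed $z$, (5.4) and (5.5) give $Q(z,m_\mu(z))=0$. Moreover,

$$\partial_mQ=V_2'(y)-z+V_2''(y)\,m+\sum_{i<d}U_i'(y)\lim_n\mathbb Eq_i(z).$$

Put $m=m_\mu(z)$ and let $z\to\infty$. Then $y\sim V_1'(z)$, and the first term dominates the others. So $\partial_mQ$ does not vanish identically on the graph of $m_\mu$. In particular $Q\neq0$, and the graph lies on an irreducible algebraic curve. By Bézout's theorem, $\partial_mQ$ has finitely many zeros on this curve.

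Being algebraic, $m_\mu$ continues analytically across $\mathbb R$ outside a finite set. On each remaining interval, $\operatorname{Im}m_\mu(x+i0)$ is analytic and algebraic. Either it vanishes identically, and the interval misses $\operatorname{supp}\mu$, or it has finitely many zeros. ∎

### 5.3 Loop equations on the mesoscopic scale

Fix $x_1\in\operatorname{supp}\mu\setminus\mathcal E_1$ and put $m_*=m_\mu(x_1+i0)$. We use $\eta,\varepsilon,\eta_*$ as in Section 3, and let $\Phi=\operatorname{Tr}f((M_1-x_1)/\eta)$.

**Lemma 5.4.** *There is a real vector field $v$ such that*

$$\mathbb E|\Phi-\mathbb E\Phi-\Lambda(v)|\to0,\qquad n\,\mathbb E\|v\|_2^2\to0.$$

*Proof.* Choose $0<\delta\le y_*/16$ so that $m_*$ is the only zero of $Q(x_1,\cdot)$ within distance $3\delta$. Consider points $z$ with $|z-x_1|\le C\eta$ and $\operatorname{Im}z\ge\eta_*$. By Rouché's theorem, $Q_n(z,\cdot)$ has a simple zero $s_n(z)$ that tends to $m_*$ uniformly, and

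$$|Q_n(z,m)|\ge c\,|m-s_n(z)|\qquad\text{for }|m-m_*|\le2\delta.\tag{5.6}$$

By Lemma 4.1, (3.5) with $r=0$, and (5.1), there is an event $\Omega'$ of probability $1-O(n^{-2})$ on which $|m(z)-m_*|\le2\delta$ for all these $z$. Off $\Omega'$ we still have $|m|\le n$. Hence $\mathbb E[\mathcal R^C|m|^2]\le C$. Since $\|G\|_2^2=n\operatorname{Im}m/\operatorname{Im}z$, we obtain from (5.5) that

$$\mathbb E|L_j|^2\le\frac C{(n\eta_*)^2},\qquad\mathbb E\|v_j\|_2^2\le\frac{Cn}{\eta_*}.\tag{5.7}$$

Let $\Delta=\sum_{i<d}|q_i-\mathbb Eq_i|$, so that $\mathbb E\Delta^2=O(n^{-2})$. On $\Omega'$, (5.4) and (5.6) give $|m-s_n|\le C(\Delta+\sum_j|L_j|)$. Expanding both sides of (5.4) around $m=s_n$ then gives

$$m-s_n=\sum_{j\le d}c_j(z)L_j+O\Big(\Delta+\Delta^2+\sum_j|L_j|^2\Big),$$

with bounded deterministic coefficients $c_j(z)$. The complement of $\Omega'$ contributes $O(1/n)$ to the means of $|m|$, $|s_n|$ and $|L_j|$. Therefore

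$$\mathbb E\Big|m-s_n-\sum_jc_jL_j\Big|\le\frac Cn+\frac C{(n\eta_*)^2}.$$

By (3.10), $\Phi=n\eta\operatorname{Re}\int m(x_1+\eta\zeta)\,d\nu_f(\zeta)$. As before we restrict to $\operatorname{Im}\zeta\ge2n^{-\varepsilon}$. Define

$$v=\frac\eta n\operatorname{Re}\int\sum_j(c_jv_j)(x_1+\eta\zeta)\,d\nu_f(\zeta).$$

Then $\Phi-\Lambda(v)$ is constant up to an error $O(\eta+n^{2\varepsilon}/(n\eta))$ in $L^1$. Since $\mathbb E\Lambda(v)=0$, the first claim follows. By (5.7), $n\mathbb E\|v\|_2^2\le C\eta^2/\eta_*=Cn^\varepsilon\eta\to0$. ∎

### 5.4 Proof of Theorem 2.4

Let $\mathsf T_t$ be the semigroup of (2.4). It is self-adjoint, with Dirichlet form $(2n)^{-1}\mathbb E\|\nabla\Psi\|_2^2$. By the spectral theorem, $\mathbb E\|\nabla\mathsf T_1\Psi\|_2^2\le n\,\mathbb E\Psi^2$. The first identity in (5.2) extends by closure to the domain of the form. Hence

$$\big|\mathbb E[\Psi\,\mathsf T_1\Lambda(v)]\big|=\big|\mathbb E\langle\nabla\mathsf T_1\Psi,v\rangle\big|\le(\mathbb E\Psi^2)^{1/2}\big(n\mathbb E\|v\|_2^2\big)^{1/2}.$$

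By Lemma 5.4, $\mathsf T_1\Lambda(v)\to0$ in $L^2$. Since $\mathsf T_1$ is a contraction on $L^1$, it follows that

$$\mathbb E[\Phi(X_1)\mid X_0]-\mathbb E\Phi\to0\qquad\text{in }L^1 .$$

The same holds for the statistic of $M_2$. By (5.1) and Lemma 5.3, Theorem 2.3 applies with $T=1$, and the theorem follows. ∎

## 6 Proof of Proposition 3.2

### 6.1 Random characteristics

A *characteristic* is a solution of $\dot z_t=-m_t(z_t)$ in $\mathbb C_+$. Going backward in time its imaginary part increases, so it extends to time $0$. The use of random characteristics, and the net argument below, follow von Soosten and Warzel [SW]. Put $\psi=n^\varepsilon/(n\eta_*)\le n^{-98\varepsilon}$.

**Lemma 6.1.** *There is an event $\Omega_0$ with $\mathbb P(\Omega_0^c)\le e^{-n^\varepsilon}$ on which the following holds. For all $0\le s\le t\le T$ and every characteristic with $|z_t|\le1$ and $\operatorname{Im}z_t\ge\eta_*$,*

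$$|m_t(z_t)-m_s(z_s)|\le\psi+C\int_s^t(T-u)\Big(\frac{\operatorname{Im}m_u(z_u)}{\operatorname{Im}z_u}\Big)^{3/2}du.\tag{6.1}$$

*Proof.* Along a characteristic define, pathwise,

$$N_t=m_t(z_t)-m_0(z_0)-\int_0^t\operatorname{tr}\big(G_uR_uG_u\big)(z_u)\,du .$$

By Lemma 3.1, the integrand is bounded by the one in (6.1). It suffices to show that $|N|\le\psi/2$ on $[0,t]$.

First fix a deterministic $z_0$, and stop when $\operatorname{Im}z_u=\eta_*/2$. Then $N$ is the martingale $-\int\operatorname{tr}(G^2dH)$. By (3.3) and $d\operatorname{Im}z_u=-\operatorname{Im}m_u\,du$, its real and imaginary parts have quadratic variation at most

$$\frac C{n^2}\int\operatorname{tr}|G_u|^4\,du\le\frac C{n^2}\int\frac{\operatorname{Im}m_u(z_u)}{(\operatorname{Im}z_u)^3}\,du\le\frac C{(n\eta_*)^2}.$$

Thus $\sup|N|\le\psi/4$ outside an event of probability $4e^{-cn^{2\varepsilon}}$. Let $\Omega_0$ be the event that this holds for all $z_0$ in an $n^{-20}$-net, of polynomial size, of $\{|z|\le n^2,\ \operatorname{Im}z\ge\eta_*\}$.

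A characteristic as in the statement has speed at most $n$, so it starts in this set. To compare it with the characteristic $z'$ from the nearest net point, use

$$|m_u(z)-m_u(z')|\le\frac{|z-z'|}2\Big(\frac{\operatorname{Im}m_u(z)}{\operatorname{Im}z}+\frac{\operatorname{Im}m_u(z')}{\operatorname{Im}z'}\Big).$$

Gronwall's inequality gives, for $u\le t$ and until $z'$ is stopped,

$$|z_u-z_u'|\le\Big(\frac{\operatorname{Im}z_0\operatorname{Im}z_0'}{\operatorname{Im}z_u\operatorname{Im}z_u'}\Big)^{1/2}|z_0-z_0'|\le Cn^{-17}.$$

So $z'$ is not stopped before time $t$. The functions that define $N$ are $Cn^4$-Lipschitz in $z$ for $\operatorname{Im}z\ge1/n$. Hence the two values of $N$ differ by less than $\psi/4$. ∎

### 6.2 Proof of Proposition 3.2

We work on $\Omega_0$. Write $m^r=m_{T-r}$, and parametrize characteristics by the remaining time.

**Step 1: approximate conservation.** Suppose that $(r,z)\in\mathcal D(1)$ and $|m^r(z)-m_*|\le y_*/4$. Let $z(s)$, $s\ge r$, be the characteristic through this point. As long as $|m^s(z(s))-m_*|\le y_*/2$, we have

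$$\operatorname{Im}z(s)\ge\eta_*+sy_*/4,\qquad\frac{\operatorname{Im}m^s(z(s))}{\operatorname{Im}z(s)}\le\frac6s .$$

Then (6.1), followed by integration of the differential equation, gives

$$|m^s(z(s))-m^r(z)|\le\psi+C\sqrt s,\qquad|z(s)-z-(s-r)m^r(z)|\le s\,(\psi+C\sqrt s).\tag{6.2}$$

By continuity, all these bounds hold for $r\le s\le r_*$, where $r_*$ is a constant so small that $C\sqrt{r_*}<y_*/8$.

**Step 2: a macroscopic scale.** Let

$$\mathcal K=\{\zeta:\ \operatorname{Im}\zeta\ge y_*/4,\ |\zeta|\le1+2|m_*|\}.$$

There is $\vartheta\in(0,\delta)$ with the following property. Suppose that $h:\mathbb C_+\to\mathbb C_+$ is holomorphic, and that every point of the segment $m_*+[i,2i]$ is within $\vartheta$ of a point where $|h-m_*|\le\vartheta$. Then $|h-m_*|\le\delta$ on $\mathcal K$. Indeed, otherwise Montel's theorem would give a limit function that equals $m_*$ on the segment but not everywhere.

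Choose $r_0<\min(r_*,T,\frac12)$ so small that $C\sqrt{r_0}\le\vartheta/4$ and $|m_\mu-m_*|\le\vartheta/4$ on $[ir_0,2ir_0]$. Let $\mathcal U$ be the set of probability measures whose Stieltjes transform is within $\vartheta/4$ of $m_\mu$ on this segment. On $\Omega$, apply (6.2) with $r=0$, $s=r_0$ and $z\in[ir_0,2ir_0]$. It shows that $h(\zeta)=m^{r_0}(r_0\zeta)$ satisfies the hypothesis above. Hence

$$|m^{r_0}(r_0\zeta)-m_*|\le\delta,\qquad\zeta\in\mathcal K.\tag{6.3}$$

**Step 3: proof of (3.5).** Let $(r,z)\in\mathcal D(r_0)$ satisfy $|m^r(z)-m_*|\le y_*/4$. By Step 1, $z(r_0)\in r_0\mathcal K$. Then (6.2) and (6.3) improve the bound to $|m^r(z)-m_*|\le2\delta\le y_*/8$. The set $\mathcal D(r_0)$ is connected, $m^r(z)$ is continuous on it, and the bound holds at $(0,ir_0)$. It therefore holds throughout.

**Step 4: proof of (3.6).** Let $d=n^{2\varepsilon}\eta$, $s=d^{2/3}$ and $h(\zeta)=m^s(s\zeta)$. By (3.5), $|h-m_*|\le2\delta$ on the disc $|\zeta-m_*|\le y_*/2$. By Cauchy's estimate, $|h'|\le8\delta/y_*\le\frac12$ on the disc $|\zeta-m_*|\le y_*/4$.

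For $(r,z)\in\mathcal D(d)$, (6.2) shows that $\xi=m^r(z)$ satisfies

$$\xi=h\big(\xi+O(d^{1/3}+\psi)\big)+O(d^{1/3}+\psi).$$

The argument of $h$ lies in the smaller disc. Hence any two such values $\xi$ differ by $O(d^{1/3}+\psi)=O(n^{-32\varepsilon})$. ∎

## 7 Proof of Lemma 5.1

Let $w(x,y)=e^{-n(V_1(x)+V_2(y)-xy)}$. We use the following known facts.

1. There are monic polynomials $p_j$ of degree $j$, and polynomials $\tilde p_j$ of degree $j$, such that $\iint p_j(x)\tilde p_i(y)w(x,y)\,dx\,dy=\delta_{ij}$. The zeros of $p_j$ are real and simple [EM].
2. The zeros of $p_j$ and $p_{j+1}$ interlace [DGK].
3. The eigenvalues of $M_1$ are determinantal with kernel $\sum_{j<n}p_j(x)\int\tilde p_j(y)w(x',y)\,dy$. Moreover, $p_j(x)=\mathbb E^{(j)}\det(x-M_1)$, where $\mathbb E^{(j)}$ refers to $j\times j$ matrices with density proportional to $e^{-nS}$. Both statements follow from the Harish-Chandra–Itzykson–Zuber formula and Andréief's identity, see [Me, EM].

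Fix $L$ and let $|j-n|\le L$, with $n$ large. By Lemma A.1, $\mathbb E^{(j)}\|M_1\|^{2j}\le R^{2j}$. Let $x$ be real with $|x|\ge16R$. The determinant $\det(1-M_1/x)$ is at least $2^{-j}$ when $\|M_1\|\le2R$, which has probability at least $3/4$. It can be negative only if $\|M_1\|>|x|$, and then its modulus is at most $(2\|M_1\|/|x|)^j$. Therefore

$$x^{-j}p_j(x)\ge\tfrac34\,2^{-j}-8^{-j}>0,$$

and all zeros of $p_j$ lie in $[-16R,16R]$.

Write $xp_j=\sum_{i\le j+1}\mathsf J_{ji}\,p_i$, where $\mathsf J_{j,j+1}=1$. We bound these coefficients by an argument known for multiple orthogonal polynomials [AKLR]. By interlacing, for $j$ within a fixed distance of $n$,

$$\frac{p_j(z)}{p_{j+1}(z)}=\int\frac{d\rho_j(x)}{z-x}$$

with a probability measure $\rho_j$ on $[-16R,16R]$. For fixed $i$, the function $\phi_i=p_{j-i}/p_{j+1}$ is a product of $i+1$ such ratios. So each of its Laurent coefficients at infinity is bounded uniformly in $n$. For every $i$, its expansion begins with $z^{-i-1}$. The identity

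$$z\phi_0-1=\sum_{i\ge0}\mathsf J_{j,j-i}\,\phi_i$$

is thus a triangular system with unit diagonal. By induction on $i$, we get $|\mathsf J_{ji}|\le C_L$ whenever $|i-n|,|j-n|\le L$.

Finally, as in [BD], the variance formula for a determinantal process gives

$$\operatorname{Var}\operatorname{Tr}M_1^l=\sum_{j<n}(\mathsf J^{2l})_{jj}-\sum_{i,j<n}(\mathsf J^l)_{ji}(\mathsf J^l)_{ij}=\sum_{j<n\le i}(\mathsf J^l)_{ji}(\mathsf J^l)_{ij}.$$

The last expression is a sum over closed paths of length $2l$ that cross level $n$ and rise by at most one at each step. Such paths stay within $2l$ of $n$. Their number and their weights are therefore bounded. ∎

## A Appendix

The next lemma is essentially known. The coercivity condition (A.1) is a version of the trapping condition of Guionnet and Maurel-Segala [GM2]. We give a proof of the form used above.

**Lemma A.1.** *The model with $S=\operatorname{Tr}V$ is confined in each of the following cases.*

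1. *$\operatorname{Hess}S\ge c$ for all $n$.*
2. *$V=\sum_ac_aM_a^{2d}+U$ with $c_a>0$ and $\deg U<2d$.*
3. *$S$ is as in Theorem 2.4.*

*In cases 2 and 3 there is $R$ such that $\mathbb E\max_a\|M_a\|^{2n}\le R^{2n}$ for all $n$. The same $R$ works for all the models $\lambda S$ with $\frac12\le\lambda\le2$.*

*Proof.* In case 1 the minimizer $X_*$ of $S$ is unique. By unitary invariance it is a tuple of scalars, independent of $n$. Integration by parts gives $\mathbb E\|X-X_*\|_2^2\le kn/c$, so the scalar matrices $\mathbb EM_a$ are bounded. For a unit vector $u$, the Bakry–Émery criterion and Herbst's argument give

$$\mathbb P\big(|\langle u,(M_a-\mathbb EM_a)u\rangle|>s\big)\le2e^{-cns^2/2}.$$

A union bound over a $\frac14$-net of the unit sphere proves confinement.

In cases 2 and 3 put $t_p=\sum_a\operatorname{tr}M_a^{2p}$. By Hölder's inequality, the normalized trace of a word of length $l$ is at most $\sum_a\operatorname{tr}|M_a|^l$ in modulus. Comparing the resulting scalar functions for large and for bounded $|x|$, we get constants independent of $p\ge0$ such that

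$$\sum_a\operatorname{tr}\big(M_a^{2p+1}\nabla_aS\big)\ge c\,t_{p+1}-C^{p+1}.\tag{A.1}$$

For $p<n$ let $q=n/(p+1)$, and integrate by parts with the vector field $t_{p+1}^{q-1}(M_a^{2p+1})_a$. We use

$$\sum_a\sum_{l=0}^{2p}\operatorname{tr}M_a^l\operatorname{tr}M_a^{2p-l}\le2\sum_{l=0}^pt_lt_{p-l},\qquad t_{2p+1}\le n\,t_pt_{p+1},\qquad(q-1)(2p+2)\le2n .$$

The first of these follows by applying Cauchy–Schwarz to the odd moments. Together with (A.1) they give

$$c\,\mathbb E\,t_{p+1}^q\le\mathbb E\Big[t_{p+1}^{q-1}\Big(C^{p+1}+4\sum_{l=0}^pt_lt_{p-l}\Big)\Big].$$

Let $\beta_p$ be the $L^{n/p}$ norm of $t_p$, with $\beta_0=k$. By Hölder's inequality,

$$c\,\beta_{p+1}\le C^{p+1}+4\sum_{l=0}^p\beta_l\beta_{p-l}.$$

The sequence defined by equality in this recursion has a generating function that solves a quadratic equation and is analytic near $0$. Hence $\mathbb Et_n=\beta_n\le C^n$. Since $\max_a\|M_a\|^{2n}\le nt_n$, the moment bound follows, with constants uniform in $\lambda$. Markov's inequality then gives confinement. ∎

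## References

[AKLR] A. I. Aptekarev, V. Kalyagin, G. López Lagomasino and I. A. Rocha, *On the limit behavior of recurrence coefficients for multiple orthogonal polynomials*, J. Approx. Theory 139 (2006).

[BGL] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BL] F. Bekerman and A. Lodhia, *Mesoscopic central limit theorem for general β-ensembles*, Ann. Inst. H. Poincaré Probab. Statist. 54 (2018).

[BK] A. Boutet de Monvel and A. Khorunzhy, *Asymptotic distribution of smoothed eigenvalue density I. Gaussian random matrices*, Random Oper. Stochastic Equations 7 (1999).

[BD] J. Breuer and M. Duits, *Central limit theorems for biorthogonal ensembles and asymptotics of recurrence coefficients*, J. Amer. Math. Soc. 30 (2017).

[DS] M. Dimassi and J. Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Cambridge University Press, 1999.

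[DGK] M. Duits, D. Geudens and A. B. J. Kuijlaars, *A vector equilibrium problem for the two-matrix model in the quartic/quadratic case*, Nonlinearity 24 (2011).

[DJ] M. Duits and K. Johansson, *On mesoscopic equilibrium for linear statistics in Dyson's Brownian motion*, Mem. Amer. Math. Soc. 255 (2018).

[DK] M. Duits and A. B. J. Kuijlaars, *Universality in the two matrix model: a Riemann–Hilbert steepest descent analysis*, Comm. Pure Appl. Math. 62 (2009).

[DKM] M. Duits, A. B. J. Kuijlaars and M. Y. Mo, *The Hermitian two matrix model with an even quartic potential*, Mem. Amer. Math. Soc. 217 (2012).

[EMZ] R. Eldan, D. Mikulincer and A. Zhai, *The CLT in high dimensions: quantitative bounds via martingale embedding*, Ann. Probab. 48 (2020).

[EM] N. M. Ercolani and K. T.-R. McLaughlin, *Asymptotics and integrable structures for biorthogonal polynomials associated to a random two-matrix model*, Phys. D 152/153 (2001).

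[EL] L. Erdős and J. Lee, *Mesoscopic eigenvalue statistics for correlated random matrices*, arXiv:2607.05848.

[Ey] B. Eynard, *Large-N expansion of the 2-matrix model*, J. High Energy Phys. (2003).

[FG] A. Figalli and A. Guionnet, *Universality in several-matrix models via approximate transport maps*, Acta Math. 217 (2016).

[Gu] A. Guionnet, *First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models*, Comm. Math. Phys. 244 (2004).

[GHW] A. Guionnet, J. Huang and X. Wang, *Bulk universality for polynomials of Wigner matrices*, arXiv:2612.10014.

[GM1] A. Guionnet and E. Maurel-Segala, *Second order asymptotics for matrix models*, Ann. Probab. 35 (2007).

[GM2] A. Guionnet and E. Maurel-Segala, *Matrix models at low temperature*, arXiv:2210.05239.

[HK] Y. He and A. Knowles, *Mesoscopic eigenvalue statistics of Wigner matrices*, Ann. Appl. Probab. 27 (2017).

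[HL] J. Huang and B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials*, Probab. Theory Related Fields 175 (2019).

[IZ] C. Itzykson and J.-B. Zuber, *The planar approximation II*, J. Math. Phys. 21 (1980).

[JNP] D. Jekel, E. A. Nikitopoulos and F. Parraud, *Asymptotic expansion for transport maps between laws of multimatrix models*, arXiv:2604.03213.

[LSY] B. Landon, P. Sosoe and H.-T. Yau, *Fixed energy universality of Dyson Brownian motion*, Adv. Math. 346 (2019).

[Me] M. L. Mehta, *A method of integration over matrix variables*, Comm. Math. Phys. 79 (1981).

[MS] J. A. Mingo and R. Speicher, *Free Probability and Random Matrices*, Springer, 2017.

[Mo] M. Y. Mo, *Universality in the two matrix model with a monomial quartic and a general even polynomial potential*, Comm. Math. Phys. 291 (2009).

[Nu] D. Nualart, *The Malliavin Calculus and Related Topics*, 2nd ed., Springer, 2006.

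[SW] P. von Soosten and S. Warzel, *Non-ergodic delocalization in the Rosenzweig–Porter model*, Lett. Math. Phys. 109 (2019).

[St] M. Staudacher, *Combinatorial solution of the two-matrix model*, Phys. Lett. B 305 (1993).
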